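# The Banach–Mazur radius of the cube has order $n^{2/3}/(\log n)^{1/6}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to universal constants, the largest Banach–Mazur distance from an $n$-dimensional real normed space to $\ell_\infty^n$. This improves both the best upper bound and the best lower bound in a problem raised by Grünbaum in 1960. We also determine the largest distance to $\ell_p^n$, for every $p$, up to logarithmic factors.

## 1. Results

For an $n$-dimensional real normed space $Y$, let $\mathcal R(Y)$ be the maximum of $d_{BM}(X,Y)$ over all $n$-dimensional $X$. By duality, $\mathcal R(Y)=\mathcal R(Y^*)$. John's theorem gives $\mathcal R(\ell_2^n)=\sqrt n$. Gluskin's theorem [Gl] and the triangle inequality give $\mathcal R(Y)\ge c\sqrt n$ for every $Y$.

Grünbaum asked for the value of $\mathcal R(\ell_\infty^n)$; see [FNY] for the history. Upper bounds $o(n)$, $Cn^{7/8}$ and $Cn^{5/6}$ were proved by Bourgain–Szarek, Szarek–Talagrand and Giannopoulos. Szarek [Sz] proved the lower bound $c\sqrt n\log n$. The lower exponent was raised to $5/9$ by Tikhomirov [Ti], to $4/7$ by Friedland, and to $5/8$ by Friedland and by Hmadi. The best previous bounds are
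$$\frac{c\,n^{2/3}}{(\log n)^{5/6}}\le \mathcal R(\ell_\infty^n)\le 2n^{2/3},$$
due to Friedland [F] and to Friedland, Naor and Youssef [FNY] respectively. We show that neither is sharp.

**Theorem 1.** There are universal constants $c,C>0$ such that for all $n\ge2$,
$$\frac{c\,n^{2/3}}{(\log n)^{1/6}}\le \mathcal R(\ell_\infty^n)=\mathcal R(\ell_1^n)\le \frac{C\,n^{2/3}}{(\log n)^{1/6}}.$$

As [FNY] point out, the radius is known for very few spaces, even up to lower-order factors. Our second result determines it for a large family. We write $|\cdot|$ for the Euclidean norm.

**Theorem 2.** Let $n\ge2$, $1\le d\le\sqrt n$ and $L=\sqrt n/d$. Suppose that $Y=(\mathbb R^n,\|\cdot\|_Y)$ satisfies
$$\|e_i\|_Y\le1,\qquad \max\{|u|,\|u\|_1/L\}\le\|u\|_Y\le d|u|\quad\text{for all } i,u. \tag{1}$$
Then
$$c\sqrt n\,d^{1/3}(\log n)^{-1/2}\le\mathcal R(Y)\le C\sqrt n\,d^{1/3}(\log n)^4 .$$
In particular, uniformly in $1\le p\le\infty$ and up to these logarithmic factors,
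$$\mathcal R(\ell_p^n)\approx n^{\frac12+\frac13\left|\frac1p-\frac12\right|}.$$

For the last statement take $d=n^{1/p-1/2}$ when $p\le2$, and use duality when $p>2$. To my knowledge the exponent was previously known only for $p=1,2,\infty$. For $p=4$, the earlier results and the triangle inequality place it between $1/2$ and $3/4$; it equals $7/12$.

**Method and credit.** The starting point is the "worst-out" idea of Ranieri, Chebira and Vetterli [RCV] for sensor placement. They replace a difficult spectral objective by a scalar potential of a frame, and remove elements one at a time according to their effect on it. We use this idea, though none of their theorems, in both directions.

* For the upper bounds, worst-out deletion is applied to a determinant (compare [AB]). It gives new structural information about a modification of the regularized determinant maximizer of [FNY]. A random rotation followed by thresholding then gains the logarithm.
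* For the lower bounds, it is applied to a mixed frame potential, to prune a coefficient matrix entry by entry. The general plan of sparsifying and then taking a union bound for a Gaussian polytope comes from [Sz, Ti, F]. Unbiased random sparsification goes back to Maurey.

**Conventions.** The symbols $\lesssim$, $c$, $C$ involve only universal constants, and we may assume that $n$ is large. The operator and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$. The orthogonal projection onto $U$ is $P_U$. The norm with unit ball $K$ is $\|\cdot\|_K$. Other notation is local to each section.

## 2. Standard tools

**(T1) Matrix Bernstein** [Tr]. Let $A_j\succeq0$ be independent $n\times n$ matrices with $\|A_j\|\le a$. If $\|\mathbb E\sum A_j\|\le\mu$ and $\mu\ge Ca\log n$, then $\|\sum A_j-\mathbb E\sum A_j\|\le\mu/4$ with probability at least $0.9$.

**(T2) Concentration** [Le]. A $1$-Lipschitz function exceeds its mean by $u$ with probability at most

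* $e^{-u^2/2}$ in Gauss space;
* $Ce^{-cvu^2}$ on $SO(v)$ with the Frobenius metric;
* $Ce^{-cu^2}$ on $\{\pm1\}^m$, if the function is convex.

On $S^{v-1}$ its variance is at most $1/(v-1)$.

**(T3) Spherical harmonics.** Let $\theta$ be uniform on $S^{v-1}$, $v\ge3$, and let $\xi=\sqrt v\,\theta_1$. Let $\varphi$ be odd with $\mathbb E\,\xi\varphi(\xi)=0$. For unit vectors $x,x'$ with $\omega=\langle x,x'\rangle$,
$$\big|\mathbb E\,\varphi(\sqrt v\langle\theta,x\rangle)\varphi(\sqrt v\langle\theta,x'\rangle)\big|\lesssim(|\omega|^3+v^{-3/2})\,\mathbb E\varphi(\xi)^2 .$$
Indeed, by the Funk–Hecke formula [Mü], the expectation equals $\sum_{l\ge3}\alpha_lG_l(\omega)$ with $\alpha_l\ge0$ and $\sum\alpha_l=\mathbb E\varphi(\xi)^2$. Here $G_l(\omega)=\mathbb E(\omega+\mathrm i\sqrt{1-\omega^2}\,\eta)^l$, where $\eta$ is a coordinate of a uniform point of $S^{v-2}$. For $l\ge3$ we have $|G_l(\omega)|\le\mathbb E(\omega^2+\eta^2)^{3/2}$.

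**(T4) Rudelson–Vershynin** [RV]. Let $h_1,\dots,h_m$ be an orthonormal basis of $\mathbb R^m$ with entries $\pm m^{-1/2}$, and let $\varepsilon_l$ be random signs. The largest norm of a principal submatrix of $\sum\varepsilon_lh_lh_l^T$ of order at most $s$ has expectation $\lesssim\sqrt{s/m}\,\log^2m$.

**(T5) Gaussian matrices.** Let $N=100n$, and let $\Gamma$ be an $n\times N$ standard Gaussian matrix with columns $g_j$. With probability $1-o(1)$, for all $j,f,w$,
$$|g_j|\le2\sqrt n,\qquad\|\Gamma^Tf\|_1\ge \tfrac N4|f|,\qquad |w|\le\frac{4|\Gamma w|}{\sqrt n}+36\sqrt{\frac{\log N}n}\,\|w\|_1 .$$
The first two follow from concentration and Gordon's inequality. The third is [RWY, Theorem 1].

## 3. A position for a convex body

**Lemma 3 (worst-out deletion).** Given $B\succeq0$ and $n+m$ vectors $x$ in $\mathbb R^n$, one can delete $m$ of them so that $\det(B+\sum xx^T)$ decreases by a factor of at most $\binom{n+m}m$.

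*Proof.* We may assume that the determinant is positive. Suppose that $n+j$ vectors remain, and put $A=B+\sum xx^T$. The numbers $x^TA^{-1}x$ sum to at most $n$. Deleting the vector with the smallest one multiplies $\det A$ by $1-x^TA^{-1}x\ge j/(n+j)$. ∎

**Lemma 4.** Let $K\subset\mathbb R^n$ be a symmetric convex body, and let $\tau$ exceed a suitable universal constant. After an invertible linear map is applied to $K$, there is a matrix $0\preceq B\preceq I$ such that the following hold, with $X=(I-B)^{1/2}$.

**(a)** $|y|^2\le\tau$ for all $y\in K$, and $Xe_i\in3K$ for all $i$.

**(b)** $B_{ii}\le1/\tau$ for all $i$. Moreover $B=t\,\mathbb Ezz^T$ for a random vector $z\in K$ and some $0\le t\le n/\tau^2$.

**(c)** There is a subspace $F$ with $\dim F\lesssim n\tau^{-19/20}$ such that $\operatorname{dist}(y,F)\le\tau^{19/40}$ for all $y\in K$.

**(d)** There is a set $S\subset[n]$ with $|S|\lesssim n\tau^{-1/5}$ such that $w^TBw\le\tau^{-1/5}|w|^2$ whenever $w$ is supported on at most $\tau^{6/5}$ coordinates, all outside $S$.

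Parts (a) and (b) are a variant of the argument in [FNY]. Parts (c) and (d) are the additional information we need.

*Proof.* Consider all configurations
$$X=X_0+\sum_{j=1}^mz_jw_j^T,\qquad B=t\Sigma,$$
subject to the following conditions:

* $m\ge0$, $t\ge0$, and $\Sigma\in\operatorname{conv}\{yy^T:y\in K\}$;
* the $n$ columns of $X_0$ and all the $z_j$ lie in $K$;
* $|w_j|\le1$, and $w_j$ has at most $\tau^{6/5}$ nonzero coordinates;
* the loads $\lambda_i=\sum_j|w_j(i)|$ are at most $2$.

Maximize
$$\det(XX^T+B)\,e^{-\tau t}\,\tau^{-4m/5}.$$
The columns of $X$ lie in $3K$, so the objective tends to zero as $m+t\to\infty$, and a positive maximum is attained. By a linear change of variables and polar decomposition, we may assume that $XX^T+B=I$ and $X\succeq0$. Then $X=(I-B)^{1/2}$.

Adding $\varepsilon yy^T$ to $B$ and $\varepsilon$ to $t$, with $\varepsilon\downarrow0$, shows that $|y|^2\le\tau$ on $K$. This proves (a).

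For (c), put $\sigma=\tau^{19/20}$. Choose $y_1,\dots,y_s\in K$ successively, each at distance more than $\sqrt\sigma$ from the span of its predecessors, for as long as possible. Then $\det(I+\sum y_ly_l^T)\ge\sigma^s$.

Apply Lemma 3 to $B$ and the columns of $X$ together with the $y_l$. Put the surviving $y_l$ into the vacated column positions, and set the corresponding coordinates of every $w_j$ to zero. This is a configuration with the same $m$ and $t$. Hence $\sigma^s\le\binom{n+s}s\le(e(1+n/s))^s$ if $s>0$, and so $s\lesssim n/\sigma$. Take $F=\operatorname{span}\{y_l\}$.

If $t=0$, then (b) and (d) are trivial. Otherwise, differentiating in $t$ gives $\operatorname{tr}\Sigma=\tau$, so some $y\in K$ has $|y|^2=\tau$. We use the identity
$$\det(I-xx^T+x'x'^T)=(1-|x|^2)(1+|x'|^2)+\langle x,x'\rangle^2. \tag{2}$$
Replacing column $i$ of $X$ by $y$ gives $B_{ii}(1+\tau)\le1$. Thus $t\tau=\operatorname{tr}B\le n/\tau$, which proves (b).

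Let $S=\{i:\lambda_i>1\}$, and let $w$ be a unit vector as in (d). Then $X\pm yw^T$ is admissible, with $m+1$ in place of $m$. Choose the sign so that $|Xw\pm y|^2\ge\tau$. The new determinant is (2) with $x=Xw$ and $x'=Xw\pm y$, so it is at least $\tau\,w^TBw$. By maximality it is at most $\tau^{4/5}$.

It remains to bound $|S|$, and we may assume $m>0$. Let $Z$ have columns $z_j$ and $W$ have rows $w_j^T$. Then
$$[X,\ B^{1/2}]=[X_0,\ Z,\ B^{1/2}]\begin{pmatrix}I&0\\W&0\\0&I\end{pmatrix}.$$
The squared singular values of the last factor are at least $1$. Their product is $\det(I+WW^T)\le2^m$, by Hadamard's inequality. Therefore $\det(X_0X_0^T+ZZ^T+B)\ge2^{-m}$.

Lemma 3 now gives a configuration with no rank-one terms, the same $t$, and determinant at least $2^{-m}/\binom{n+m}m$. Maximality yields $\tau^{4/5}\le2e(1+n/m)$, so $m\lesssim n\tau^{-4/5}$. Finally, $|S|\le\sum\lambda_i\le m\tau^{3/5}\lesssim n\tau^{-1/5}$. ∎

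## 4. The upper bound in Theorem 1

Let $K$ be a symmetric convex body, and put
$$\operatorname{cost}(T)=\Big(\sum_i\|Te_i\|_K^2\Big)^{1/2}.$$
As in [FNY], normalizing the columns of an invertible $T$ and applying Cauchy–Schwarz gives
$$d_{BM}(K,\ell_1^n)\le\operatorname{cost}(T)\,\max_{y\in K}|T^{-1}y| .$$
Apply Lemma 4 with $\tau=(n/\log n)^{1/3}$. Since $\sqrt{n\tau}=n^{2/3}(\log n)^{-1/6}$, it suffices to find $T$ with
$$\operatorname{cost}(T)\lesssim\sqrt n,\qquad |T^{-1}y|\lesssim\sqrt\tau\quad(y\in K). \tag{3}$$
Put $r=n/\tau$. Then $\operatorname{tr}B\le r$ and $tr\le n\log n$.

### Step 1. Repairing the small singular values of $X$

Let $V$ be the spectral subspace of $B$ for eigenvalues at least $1/2$. Put $P=P_V$, $v=\dim V$ and $p_i=Pe_i$. Since $P\preceq2B$, we have $v\le2r$ and $|p_i|^2\le2/\tau$.

Take $M=\lceil Cr\log n\rceil$ independent copies $z_j$ of $z$, and let $Z=\sqrt{t/M}\,[z_1,\dots,z_M]$. Each summand of $ZZ^T$ has norm at most $r/M$. By (T1) we may fix an outcome with $\|ZZ^T-B\|\le1/4$.

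Then $\|Z\|\le2$ and $PZZ^TP\succeq P/4$. The pseudoinverse $R=(PZ)^+$ satisfies $PZR=P$ and $\|R\|\le2$. Its rows $\rho_j$ lie in $V$, and $\sum|\rho_j|^2\le4v$. Also
$$\|Zx\|_K\le\sqrt{t/M}\,\|x\|_1\le\sqrt t\,|x| . \tag{4}$$
Consequently, for any $M\times n$ matrix $A$,
$$\|A\|_F^2\lesssim r/\log n\quad\Longrightarrow\quad\operatorname{cost}(ZA)\lesssim\sqrt n. \tag{5}$$

Let $O$ be a rotation of $V$, extended by zero on $V^\perp$, and define
$$T_1=X+ZRO .$$
The equation $T_1u=y$ is the triangular system
$$(X+O)Pu=Py,\qquad X(I-P)u=(I-P)(y-ZROPu).$$
We have $X\preceq2^{-1/2}I$ on $V$ and $X\succeq2^{-1/2}I$ on $V^\perp$. Hence $\|T_1^{-1}\|\lesssim1$ for every $O$.

Let $X^\dagger$ be the inverse of $X$ on $V^\perp$, extended by zero on $V$. The same system shows that
$$T_1^{-1}(F+\operatorname{range}Z)\subset U:=V+X^\dagger(F+\operatorname{range}Z). \tag{6}$$
The subspace $U$ does not depend on $O$, and $\dim U\lesssim r\tau^{1/20}$.

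If $v\le r/\log n$, then $T_1$ already satisfies (3), by (5). So assume that $v>r/\log n$, and take $O$ Haar distributed in $SO(V)$.

### Step 2. Thresholding

Let $\xi$ be as in (T3), and put $h=\frac1{20}\sqrt{\log n}$. Define
$$f(x)=a\operatorname{sgn}(x)(|x|-h)_+,\qquad\varphi(x)=f(x)-x,$$
where $a\ge1$ is chosen so that $\mathbb E\,\xi f(\xi)=1$.

The density of $\xi$ is at least $ce^{-x^2}$ for $x^2\le v/2$. Thus $1/a\ge\mathbb P(|\xi|\ge h+1)\ge ce^{-(h+2)^2}$, which gives $a\le\tau^{1/100}$. Both $f$ and $\varphi$ are odd and $a$-Lipschitz, and
$$\mathbb E|f(\xi)|\le1/h,\qquad\mathbb E\,\xi\varphi(\xi)=0,\qquad\mathbb E\varphi(\xi)^2\le a^2 .$$

Let $\mathcal G=\{i\notin S:|p_i|^2\ge1/(\tau\log n)\}$. Then
$$\sum_{i\notin\mathcal G}|p_i|^2\le r/\log n+2|S|/\tau\lesssim r/\log n. \tag{7}$$
Write $\hat x=x/|x|$. For $i\in\mathcal G$ and $\rho_j\ne0$, put $\xi_{ji}=\sqrt v\langle\hat\rho_j,O\hat p_i\rangle$. This variable has the law of $\xi$, and $(RO)_{ji}=v^{-1/2}|\rho_j||p_i|\xi_{ji}$. For these pairs define
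$$\Delta_{ji}=v^{-1/2}|\rho_j||p_i|\,\varphi(\xi_{ji}),$$
and put $\Delta_{ji}=0$ otherwise. Thus $RO+\Delta$ is obtained from $RO$ by replacing each $\xi_{ji}$ with $f(\xi_{ji})$.

**Claim A.** $\mathbb E\operatorname{cost}(Z(RO+\Delta))^2\lesssim n$.

The columns outside $\mathcal G$ are handled by (5) and (7). For $i\in\mathcal G$, (4) bounds the $K$-norm of column $i$ by
$$c_i=\sqrt{t/(Mv)}\;|p_i|\sum_j|\rho_j|\,|f(\xi_{ji})| .$$
By Cauchy–Schwarz, $\mathbb Ec_i\le2\sqrt t\,|p_i|/h$.

As a function of the uniform vector $O\hat p_i$, the quantity $c_i$ has gradient $\sqrt{t/M}\,|p_i|R^Tx$ for some $x$ with $\|x\|_\infty\le a$. It is therefore $2a\sqrt t\,|p_i|$-Lipschitz. By (T2),
$$\mathbb Ec_i^2\lesssim t|p_i|^2(h^{-2}+a^2/v)\lesssim t|p_i|^2/\log n .$$
The sum over $i$ is $\lesssim tr/\log n\le n$.

**Claim B.** $\|\Delta\|\lesssim a\log n$ with probability at least $0.9$.

Fix a unit vector $x\in\mathbb R^M$. For $i\in\mathcal G$, the coordinate $(\Delta^Tx)_i$ is an odd function of $O\hat p_i$. Its gradient is $|p_i|\sum_jx_j\varphi'(\xi_{ji})\rho_j$, which has norm at most $2a|p_i|$. By (T2),
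$$\mathbb E|\Delta^Tx|^2\le\frac{4a^2}{v-1}\sum_i|p_i|^2\le8a^2 .$$
Entrywise comparison gives $\|\Delta(O)-\Delta(O')\|_F\le2a\|O-O'\|_F$. Now apply concentration on $SO(V)$ to $|\Delta^Tx|$, for $x$ in a $\frac12$-net of the sphere of size at most $5^M$. This gives $\|\Delta\|\lesssim a(1+\sqrt{M/v})\lesssim a\log n$.

**Claim C.** $\mathbb E\|\Delta P_U\|_F^2\lesssim r/\log n$.

Row $j$ of $\Delta$ is a function of the uniform vector $O^T\hat\rho_j$. Its second-moment matrix is $(|\rho_j|^2/v)\,\mathcal C$, where $\mathcal C$ is supported on $\mathcal G\times\mathcal G$ and does not depend on $j$. With $\omega_{il}=\langle\hat p_i,\hat p_l\rangle$, (T3) gives
$$|\mathcal C_{il}|\lesssim a^2|p_i||p_l|\,(|\omega_{il}|^3+v^{-3/2}).$$
Schur's test with weights $|p_i|$ yields
$$\|\mathcal C\|\lesssim a^2\Big(v^{-1/2}+\max_{i\in\mathcal G}\sum_{l\in\mathcal G}|p_l|^2|\omega_{il}|^3\Big).$$

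Fix $i\in\mathcal G$. The numbers $|p_l|^2\omega_{il}^2=\langle\hat p_i,e_l\rangle^2$ sum to at most $1$. Put $\eta=\tau^{-1/10}\sqrt{\log n}$. The indices with $|\omega_{il}|\le\eta$ contribute at most $\eta$.

By the definition of $\mathcal G$, the remaining indices form a set $J$ of size at most $\tau\log n/\eta^2=\tau^{6/5}$, disjoint from $S$. By Lemma 4(d) and $P\preceq2B$, they contribute at most
$$\sum_{l\in J}\langle\hat p_i,e_l\rangle^2\le\|P_{JJ}\|\le2\tau^{-1/5},$$
where $P_{JJ}$ is the principal submatrix. Hence $\|\mathcal C\|\lesssim a^2\eta$. Since $U$ is deterministic,
$$\mathbb E\|\Delta P_U\|_F^2\le4\|\mathcal C\|\dim U\lesssim r\,\tau^{\frac1{50}-\frac1{10}+\frac1{20}}\sqrt{\log n}\lesssim r/\log n .$$

### Step 3. Conclusion

By Markov's inequality, some $O$ satisfies the bounds in all three claims, up to constants. Put
$$T=X+Z(RO+\Delta)-Z\Delta P_U=T_1+Z\Delta P_{U^\perp}.$$
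Lemma 4(a), Claims A and C, and (5) give $\operatorname{cost}(T)\lesssim\sqrt n$.

Write $T=T_1(I+\mathcal N)$, where $\mathcal N=T_1^{-1}Z\Delta P_{U^\perp}$. By (6), the range of $\mathcal N$ lies in $U$. Hence $\mathcal N^2=0$ and $T^{-1}=(I-\mathcal N)T_1^{-1}$. (Square-zero perturbations are used for a different purpose in [F].)

For $y\in K$, Lemma 4(c) and (6) give $|P_{U^\perp}T_1^{-1}y|\lesssim\tau^{19/40}$. By Claim B,
$$|T^{-1}y|\lesssim\sqrt\tau+\tau^{\frac1{100}+\frac{19}{40}}\log n\lesssim\sqrt\tau .$$
This proves (3). ∎

## 5. The lower bounds

Let $N=100n$, and let $\Gamma$ be an $n\times N$ matrix with columns $g_j$. Given $b>0$ and weights $\rho_1,\dots,\rho_N>0$, put $\varrho=\sum\rho_j$ and $D=(b/\varrho)\operatorname{diag}(\rho_j)$. For an $N\times n$ matrix $W$ with columns $w_i$, define
$$M=[\Gamma W,\ \Gamma D^{1/2},\ \sqrt b\,I],\qquad A=MM^T,\qquad\Pi(W)=M^TA^{-1}M .$$
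The matrix $\Pi$ is the projection onto the row space of $M$. It is also the Gram matrix of the Parseval frame formed by the columns of $A^{-1/2}M$. Put
$$Q=I-(\Gamma W)^TA^{-1}\Gamma W,\qquad s_j=g_j^TA^{-1}g_j,$$
$$q(W)=\operatorname{tr}Q,\qquad m(W)=b\operatorname{tr}A^{-1}.$$
Expanding $n=\operatorname{tr}(A^{-1}A)$ gives
$$q=m+\sum_jD_{jj}s_j. \tag{8}$$
The number $\sqrt q$ is the Frobenius norm of the first $n$ columns of $I-\Pi$, and $\sqrt m$ is that of the last $n$ columns of $\Pi$. Therefore
$$\sqrt q\text{ and }\sqrt m\text{ are 1-Lipschitz functions of }\Pi\text{ in }\|\cdot\|_F. \tag{9}$$

### 5.1. Worst-out pruning

**Lemma 5.** Suppose that $c_i>0$, $c_i\ge\|w_i\|_1$ and $\rho_j\ge\sum_ic_i|W_{ji}|$ for all $i,j$. Suppose also that $k>0$, $q(W)\le100k$ and
$$H\ge C\,(k\varrho/b+N^2/k+N\log N).$$
Then there is a matrix $\widetilde W$ with at most $H$ nonzero entries, each an integer multiple of the corresponding entry of $W$, such that
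$$\|\Pi(\widetilde W)-\Pi(W)\|_F^2\le k,\qquad\|\tilde w_i\|_1\le10c_i,\qquad|\tilde w_i|^2\le|w_i|^2+1000\,c_i^2N/H .$$

*Proof.* We modify $W$ one entry at a time. Let $\Pi_0$ be the initial projection, and use the potential
$$\Phi=\|\Pi-\Pi_0\|_F^2=2n-2\operatorname{tr}(\Pi\Pi_0).$$
Here $\operatorname{tr}(\Pi\Pi_0)$ is the mixed frame potential of the current and initial frames. A step selects a nonzero entry and, by a fair coin, either deletes it or doubles it.

*The effect of one step.* Let the selected entry be $x=W_{ji}$, and put
$$\gamma_{ji}=g_j^TA^{-1}\Gamma w_i,\qquad\theta=|x|\sqrt{s_jQ_{ii}},\qquad\zeta=|x\gamma_{ji}| .$$
Assume that $\zeta\le1/2$. Let $u=M^TA^{-1}g_j$, so that $|u|^2=s_j$ and $\langle u,e_i\rangle=\gamma_{ji}$. The step replaces $M^T$ by $(I\pm xe_iu^T)M^T$.

If $u=0$, nothing changes. Otherwise the part of the row space orthogonal to $u$ is fixed. Modulo that part, $u/|u|$ is sent to
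$$(1\pm x\gamma_{ji})\,u/|u|\ \pm\ x|u|(I-\Pi)e_i .$$
So one direction of the row space rotates in a fixed plane, by an angle $\phi_\pm$ with
$$\tan\phi_\pm=\pm x\sqrt{s_jQ_{ii}}\,/(1\pm x\gamma_{ji}).$$
It follows that $|\phi_\pm|\le2\theta$ and $|\phi_++\phi_-|\le\frac83\theta\zeta$.

As a function of the angle $\phi$, the potential is a constant plus a sinusoid in $2\phi$ of amplitude at most $1$. Thus $|\Phi'|\le2$ and $|\Phi''|\le4$. The expected increase of $\Phi$ is at most
$$|\phi_++\phi_-|+\phi_+^2+\phi_-^2\le10(\theta^2+\zeta^2). \tag{10}$$

*The choice of entry.* For the current matrix put
$$y_{ji}=|W_{ji}|/c_i,\qquad z_{ji}=c_i|W_{ji}|/\rho_j .$$
Call the sums $\sum_jy_{ji}$ and $\sum_iz_{ji}$ the loads. Initially they are at most $1$. Stop when at most $H$ nonzero entries remain, or $\Phi>k$, or some load exceeds $10$.

Before stopping, (9) gives $q\le121k$. Then (8) gives $\sum\rho_js_j\le G:=121k\varrho/b$. Also $\sum_i\gamma_{ji}^2\le s_j$. Hence the five quantities
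$$y_{ji},\qquad z_{ji},\qquad y_{ji}Q_{ii},\qquad z_{ji}\rho_js_j,\qquad\rho_j\gamma_{ji}^2$$
have sums over $(j,i)$ at most $10N$, $10N$, $1210k$, $10G$ and $G$ respectively.

Divide each quantity by its bound and add the five ratios to obtain a score. Select the nonzero entry of least score. If there are $h>H$ nonzero entries, its score is at most $5/h$. Since $x^2=y_{ji}z_{ji}\rho_j$,
$$y_{ji},z_{ji}\le\frac{50N}H,\qquad\theta^2\lesssim\frac{kG}{h^2},\qquad\zeta^2\lesssim\frac{N^2G}{h^3}\le\frac{kG}{h^2}.$$
The bound $\zeta^2\lesssim N^2G/h^3$ and the hypothesis on $H$ ensure that $\zeta\le1/2$.

The expected number of steps at each value of $h$ is at most $2$, so the process stops almost surely. By (10), at the stopping time
$$\mathbb E\Phi\lesssim\sum_{h>H}kG/h^2\lesssim kG/H .$$
For $C$ large, the probability that it stops with $\Phi>k$ is at most $1/4$.

*The loads.* Put $\kappa=100N/H\le1/\log N$, and fix a column $i$. Entries with initial $y_{ji}>\kappa$ are never selected. All the others always satisfy $y_{ji}\le\kappa$.

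The product of $1+y_{ji}/\kappa$ over the latter entries is a nonnegative martingale, with initial value at most $e^{1/\kappa}$. If the load exceeds $10$, this product is at least $2^{9/\kappa}$. That has probability at most $e^{-5/\kappa}\le N^{-5}$. The same argument applies to each row, with $z_{ji}$ in place of $y_{ji}$.

So with positive probability the process stops with at most $H$ entries, with $\Phi\le k$, and with all loads at most $10$. Modified entries of column $i$ have size at most $\kappa c_i$, so their squares sum to at most $10\kappa c_i^2$. ∎

### 5.2. A fixed coefficient matrix

**Lemma 6.** Fix $W,\rho,b$ and an integer $1\le k\le n/4$. Suppose that at least $n/2$ columns of $W$ satisfy $|w_i|^2\le\beta$. If $\Gamma$ is standard Gaussian, then with probability at least $1-2^{N+1}e^{-k^2}$,
$$\frac{n}{8\,(1+48\beta(m+k)/b)}\le q\le7(m+k).$$

*Proof.* Fix an $N\times N$ matrix $S\succeq0$ and a $k$-dimensional subspace $E\subset\mathbb R^N$. Put $R_S=(\Gamma S\Gamma^T+bI)^{-1}$. We claim that with probability at least $1-e^{-k^2}$,
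$$\|R_S^{1/2}\Gamma P_E\|_F^2\le6k(\operatorname{tr}R_S+k/b). \tag{11}$$

Let $S'=S^{1/2}(I-P_{S^{1/2}E})S^{1/2}$. It vanishes on $E$, so $R_{S'}$ is independent of $\Gamma P_E$. The difference $S-S'$ is positive semidefinite of rank at most $k$. Hence $R_S\preceq R_{S'}\preceq I/b$ and $\operatorname{tr}R_{S'}\le\operatorname{tr}R_S+k/b$. Conditionally on $R_{S'}$, Gaussian concentration gives
$$\|R_{S'}^{1/2}\Gamma P_E\|_F\le\sqrt{k\operatorname{tr}R_{S'}}+k\sqrt{2/b}$$
with the stated probability. Squaring proves (11).

Write $\mu=(m+k)/b$. Apply (11) with $S=WW^T+D$ to all coordinate subspaces of dimension $k$. It follows that fewer than $k$ indices have $s_j>6\mu$. Since $D_{jj}s_j\le1$ and $\operatorname{tr}D=b$, identity (8) gives $q\le m+k+6b\mu=7(m+k)$.

For the other bound, choose at least $n/(4k)$ disjoint $k$-sets $J$ of columns with $|w_i|^2\le\beta$. For each $J$, apply (11) with $S=WW^T+D-W_JW_J^T$ and with $E$ containing the columns of $W_J$. Here $\operatorname{tr}R_S\le\mu$.

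The matrix $Y_J=R_S^{1/2}\Gamma W_J$ then has nuclear norm at most
$$\|R_S^{1/2}\Gamma P_E\|_F\,\|W_J\|_F\le k\sqrt{12\beta\mu}.$$
So at least $k/2$ of its $k$ squared singular values are at most $48\beta\mu$. By the Woodbury identity, $Q_{JJ}=(I+Y_J^TY_J)^{-1}$. Thus $\operatorname{tr}Q_{JJ}\ge k/(2(1+48\beta\mu))$, and we sum over $J$.

In total, (11) was used at most $2^{N+1}$ times. ∎

### 5.3. Proof of the lower bounds in Theorems 1 and 2

Let $Y$ satisfy (1). Put
$$\beta_0=\min\{L^2,\log n\},\qquad\tau=c_0\Big(\frac{d^2}{\beta_0^2\log n}\Big)^{1/3},$$
where $c_0$ is a small constant. We show that $\mathcal R(Y)\gtrsim\sqrt{n\tau}$. This gives the lower bound of Theorem 2 because $\beta_0\le\log n$. It gives that of Theorem 1 because $d=\sqrt n$ and $\beta_0=1$ for $Y=\ell_1^n$. By Gluskin's bound we may assume that $\tau\ge1$.

Set
$$\beta=C_1\beta_0,\qquad k_0=\Big\lfloor\frac n{10^5\beta\tau}\Big\rfloor,\qquad H=\lceil C_2\tau nL^2\rceil .$$
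The constants are chosen in the order $C_1,C_2,c_0$, with $C_1,C_2\ge1$. For large $n$ we have $k_0\ge1$ and $H\ge c_0n^{4/3}/\log n$.

**The random body.** Consider all triples $(\widetilde W,\rho,k)$ such that:

* $\widetilde W$ has at most $H$ nonzero entries, all in $n^{-10}\mathbb Z\cap[-n^2,n^2]$;
* at least $n/2$ columns of $\widetilde W$ have squared length at most $\beta$;
* the $\rho_j$ are integers in $[1,n^3]$, and $k$ is an integer in $[k_0,n/4]$.

There are at most $\exp(CH\log n)$ such triples. On the other hand,
$$\frac{k_0^2}{H\log n}\gtrsim\frac{1}{C_1^2C_2c_0^3}.$$
So for $c_0$ small there is a matrix $\Gamma$ that satisfies (T5) and also the conclusion of Lemma 6, with $b=k/\tau$, for every triple. Fix such a $\Gamma$, and let $K=\operatorname{conv}\{\pm g_j\}$.

Suppose, for a contradiction, that $d_{BM}(K,Y)\le\delta:=\sqrt{n\tau}/8$.

**A basis with small inverse.** Choose $T_0$ with $\|T_0\|_{Y\to K}\le L$ and $\|T_0^{-1}\|_{K\to Y}\le\delta/L$. By (1) we may write $T_0e_i=\Gamma w_i^0$ with $\|w_i^0\|_1\le L$. Also by (1), $\|T_0^{-1}g_j\|_1\le\delta$ for all $j$. Summing over $j$ and using (T5), we see that the rows $f_i$ of $T_0^{-1}$ satisfy $\sum|f_i|\le4\delta$.

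By (1) again, $T_0$ maps the Euclidean ball into $\sqrt nK$. Hence, for a standard Gaussian vector $g$,
$$\|T_0\|_F^2=\mathbb E|T_0^Tg|^2\le n\,\mathbb E\max_j\langle g_j,g\rangle^2\lesssim n^2\log n .$$
The last inequality in (T5) now gives $\sum|w_i^0|^2\lesssim n\log n$. Since also $|w_i^0|\le L$, we have $\sum|w_i^0|^2\lesssim n\beta_0$.

Put $a_i=(1+n|f_i|/(4\delta))^{1/2}$ and $T=T_0\operatorname{diag}(a_i)$. Then $\sum a_i^2\le2n$ and
$$\|T^{-1}\|_F^2=\sum_i|f_i|^2/a_i^2\le16\delta^2/n=\tau/4 .$$
Let $W$ have columns $a_iw_i^0$, with entries rounded toward zero to multiples of $n^{-10}$. Then $\|\Gamma W-T\|\lesssim n^{-8}$, so
$$\|(\Gamma W)^{-1}\|_F^2\le\tau. \tag{12}$$

Take $c_i=La_i$ and $\rho_j=1+\lfloor\sum_ic_i|W_{ji}|\rfloor$. Then $\varrho\le N+\sum c_i^2\le102nL^2$. By Markov's inequality, at least $n/2$ indices satisfy both
$$c_i^2\le8L^2\quad\text{and}\quad|w_i|^2\lesssim\beta_0. \tag{13}$$

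**The choice of scale.** With $b=k/\tau$, the quantity $q(W)$ is nondecreasing in $k$ and is at most $n$. Let $k$ be the first member of $k_0,2k_0,4k_0,\dots$ for which $q(W)\le100k$. Then
$$k=k_0\quad\text{or}\quad q(W)>50k. \tag{14}$$
In either case $k\le n/4$. By (12), $m(W)\le b\tau=k$.

**The contradiction.** We have $k\varrho/b\le102\tau nL^2$ and $N^2/k\lesssim C_1\tau nL^2$. So Lemma 5 applies if $C_2$ is large. By (13) and $H\ge nL^2$, the resulting $\widetilde W$ has at least $n/2$ columns of squared length at most $\beta$, provided $C_1$ is a large universal constant. Thus $(\widetilde W,\rho,k)$ is one of our triples.

By (9), $m(\widetilde W)\le4k$. Lemma 6 therefore gives
$$\frac n{8(1+240\beta\tau)}\le q(\widetilde W)\le35k. \tag{15}$$
By (9) again, $q(W)\le(\sqrt{35}+1)^2k<50k$. So (14) forces $k=k_0$. But then (15) gives $k_0\ge n/(67480\,\beta\tau)$, contrary to the definition of $k_0$. ∎

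This completes the proof of Theorem 1.

## 6. The upper bound in Theorem 2

Given $K$, apply Lemma 4 with $\tau=C_3d^{2/3}\log^2n$, where $C_3$ is a large constant. Put $E=I-X$, so that $0\preceq E\preceq B$. By Lemma 4(b), $E_{ii}\le1/\tau$ and $|E^{1/2}x|\le\sqrt t\max_{y\in K}\langle x,y\rangle$. By duality,
$$\|E^{1/2}u\|_K\le\sqrt t\,|u|\le(\sqrt n/\tau)|u| . \tag{16}$$

The correction $E$ may be large on sparse vectors, so the identity $X+E$ need not be a good isomorphism. We make the correction act on a mixed copy of its input instead. The mixing is imposed by sparse equations on auxiliary coordinates.

**A small set of coordinates.** Let $m=2^s$ be the largest power of two with $(2s+1)m\le n$. Put $\eta=m/(2n)$, which is of order $1/\log n$.

Include each coordinate in a set $J$ independently with probability $\eta$. Apply (T1) to the matrices $\mathbf 1_{i\in J}E^{1/2}e_ie_i^TE^{1/2}$, with $a=1/\tau$ and $\mu=\eta$. With positive probability, $|J|\le m$ and
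$$E^{1/2}(I-P_J)E^{1/2}\preceq(1-\eta/2)I,$$
where $P_J$ is the coordinate projection. Enlarge $J$ to size $m$. Then
$$\|E(I-P_J)\|\le1-\eta/4. \tag{17}$$

**Mixing.** Let $A=E_{JJ}$, and let $\mathsf H$ be the orthogonal Walsh–Hadamard matrix of order $m$. We claim that there are diagonal sign matrices $D,D'$ such that $O=D\mathsf HD'\mathsf H$ satisfies
$$|A^{1/2}Ou|\lesssim\tau^{-1/2}+(L^2/m)^{1/4}\log^2n\qquad\text{if }|u|\le1,\ \|u\|_1\le L. \tag{18}$$
The argument uses ideas from fast Johnson–Lindenstrauss transforms [AC, KW].

Let $k=\lceil L^2\rceil$. The claim is trivial if $k>m$, so assume $k\le m$. Sorting coordinates into blocks of size $k$ shows that each $u$ in (18) lies in twice the convex hull of the $k$-sparse unit vectors. It therefore suffices to treat a $\frac12$-net of the unit sphere of each $k$-dimensional coordinate subspace. These nets have at most $(5m)^k$ points in total.

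Put $k'=\lceil\sqrt{km}\rceil$. By (T4), choose $D'$ so that all principal submatrices of $\mathsf HD'\mathsf H$ of order at most $2k'$ have norm $\lesssim(k/m)^{1/4}\log^2n$. For a net point $u$, write $\mathsf HD'\mathsf Hu=x'+x''$, where $x'$ consists of the $k'$ largest coordinates. Then
$$|x'|\lesssim(k/m)^{1/4}\log^2n,\qquad\|x''\|_\infty\le k'^{-1/2}.$$
As a function of the signs in $D$, the quantity $|A^{1/2}Dx''|$ is convex and $k'^{-1/2}$-Lipschitz, with mean square at most $1/\tau$. By (T2), some $D$ makes it $\lesssim\tau^{-1/2}+\sqrt{k\log n/k'}$ at all net points. This proves (18).

**The isomorphism.** The fast Walsh–Hadamard factorization gives $O^T=F_{2s}\cdots F_1$, where each $F_l$ is orthogonal and has two nonzero entries per column.

Choose disjoint coordinate blocks $J_0=J,J_1,\dots,J_{2s}$, each of size $m$. Write $u_l\in\mathbb R^m$ for the restriction of $u$ to $J_l$. Put $\Lambda=8\sqrt{2s}/\eta\lesssim\log^{3/2}n$, and define $G$ by
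$$(Gu)_l=\Lambda(u_l-F_lu_{l-1})\qquad(1\le l\le2s),$$
leaving all other coordinates unchanged. Let $Ru$ be the vector $Ou_{2s}$ placed in block $J$. Set
$$T=XG+ER .$$

If $v=Gu$, then $|u_l-F_l\cdots F_1v_0|\le\sqrt{2s}\,|v|/\Lambda=\eta|v|/8$ for each $l$. Hence $\|G^{-1}\|\lesssim\sqrt s$ and $\|RG^{-1}-P_J\|\le\eta/8$. Now
$$TG^{-1}=I-E(I-P_J)+E(RG^{-1}-P_J).$$
By (17), this matrix has an inverse of norm at most $8/\eta$. So $\|T^{-1}\|\lesssim\log^{3/2}n$. By (1) and Lemma 4(a),
$$\|T^{-1}\|_{K\to Y}\lesssim d\sqrt\tau\,\log^{3/2}n .$$

Finally, let $\|u\|_Y\le1$, so that $|u|\le1$ and $\|u\|_1\le L$. Then $\|XGu\|_K\le3\|Gu\|_1\lesssim\Lambda L$. By (16) and (18),
$$\|ERu\|_K\le\frac{\sqrt n}\tau\,|A^{1/2}Ou_{2s}|\lesssim\frac{\sqrt n}\tau\big(\tau^{-1/2}+d^{-1/2}\log^{9/4}n\big)\lesssim L\log^{1/4}n .$$
Thus $\|T\|_{Y\to K}\lesssim L\log^{3/2}n$, and
$$d_{BM}(K,Y)\lesssim Ld\sqrt\tau\,\log^3n\lesssim\sqrt n\,d^{1/3}\log^4n. \qquad∎$$

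The correct power of the logarithm for $p\notin\{1,2,\infty\}$ remains open.
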